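\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mc}{\operatorname{mc}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
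\newenvironment{construction}[1]
 {\begin{tcolorbox}[colback=white,arc=0pt,boxrule=0.8pt]\textbf{#1}}
 {\end{tcolorbox}}

\title{Cut-Preserving Vertex Sparsifiers Need Superexponential Size\\ Even at Constant Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{cut-preserving vertex sparsifier} of a graph with $k$ terminals is another graph on the same terminals in which the minimum cut for every bipartition of the terminals has approximately the same value. Exact sparsifiers with $2^{2^k}$ vertices always exist. A central question in the area is how much is gained by allowing an error of $1+\eps$. For planar and for quasi-bipartite graphs, the size drops to nearly linear in $k$.

We show that general graphs behave very differently. For every sufficiently small $\eps$ and every $k$ larger than a constant times $1/\eps^2$, there is an undirected graph with $k$ terminals for which every sparsifier of quality $1+\eps$ has at least
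\[
2^{(\eps^2k)^{\Omega(1/\eps^2)}}
\]
vertices. The sparsifier may be an arbitrary undirected graph; it need not be a contraction or a minor of the input. In particular, for every $t$ there is a \emph{constant} $\eps>0$ for which $2^{k^t}$ vertices are necessary, far more than the number of cuts being preserved. At $\eps=\Theta(1/\sqrt k)$, the size is already doubly exponential.

The proof uses approximate cut values to test the internal structure of a sparsifier. Its ingredients are a lookup gadget built from a hyperplane arrangement in Gaussian space, an uncrossing argument that tolerates errors, and a probabilistically checkable proof of proximity.
\end{abstract}

\section{Introduction}\label{sec:intro}

In many computations on a large network, only a few of its vertices ever interact with the outside world. It is then natural to replace the network by a summary that behaves in the same way at these vertices and whose size depends only on their number. Assadi, Khanna, Li and Tannen~\cite{AKLT} formalized this idea as \emph{dynamic sketching}. They gave summaries of polynomial size for matchings and edge connectivity. They also showed that sketching the $s$-$t$ maximum flow is equivalent to preserving all minimum cuts between the terminals, and that doing so exactly takes exponential space.

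Since exact preservation is expensive, one would like to allow a small error. One would also like the summary to be a graph, so that it can be substituted for the original inside a larger network. Are there small graphs that preserve all terminal cuts within a factor of $1+\eps$? The study of this question goes back to Andoni, Gupta and Krauthgamer~\cite{AGK}, and the answer is positive for several classes of graphs. For general graphs, we know of no published result that excludes size $\poly(k/\eps)$, and of none that avoids doubly exponential size.

In this paper we answer the question in the negative, and by a large margin. We first fix the definitions, then review earlier work, and then state our results.

\subsection{Cut-Preserving Sketches and Sparsifiers}

All graphs are finite and undirected, with nonnegative capacities. For a set $U$ of vertices, $\cut_G(U)$ is the total capacity of the edges with exactly one endpoint in $U$. Given a set $T$ of $k$ terminals and $S\subseteq T$, let
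\[
\mc_G(S)=\min\{\cut_G(U): U\cap T=S\}.
\]

\begin{definition}\label{def:sparsifier}
A graph $H$ with $T\subseteq V(H)$ is a \emph{sparsifier of quality $q$} for $(G,T)$ if
\[
\mc_G(S)\le \mc_H(S)\le q\cdot \mc_G(S)\qquad\text{for every } S\subseteq T.
\]
Its \emph{size} is $|V(H)|$.
\end{definition}

Nothing else is required of $H$. Its non-terminal vertices need not come from $G$, and its capacities may be arbitrary nonnegative reals. A \emph{cut-preserving sketch} is any data structure from which the values $\mc_G(S)$ can be recovered. The table of all $2^k$ values is always an exact sketch.

\subsection{Connection to Existing Work}

\paragraph{Exact sparsifiers.}
Hagerup, Katajainen, Nishimura and Ragde~\cite{HKNR} showed that quality $1$ is possible with $2^{2^k}$ vertices. Lower bounds of $2^{\Omega(k)}$ are due to Krauthgamer and Rika~\cite{KR} and to Khan and Raghavendra~\cite{KhR}. Karpov, Pilipczuk and Zych-Pawlewicz~\cite{KPZ} proved a doubly exponential lower bound for exact sparsifiers obtained by contractions. None of these bounds is known to survive a constant relative error.

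\paragraph{Approximate sparsifiers.}
Without non-terminal vertices, quality $O(\log k/\log\log k)$ is achievable~\cite{Moitra} and quality $\widetilde\Omega(\sqrt{\log k})$ is necessary~\cite{MM}. With non-terminal vertices, quality $1+\eps$ and size $\poly(k/\eps)$ are achievable for quasi-bipartite graphs~\cite{AGK} and for planar graphs~\cite{CT}. In both cases the size can be made nearly linear in $k$~\cite{JLLS,CT}.

The lower bound closest to ours is that of Chen and Tan~\cite{CT}: \emph{contraction-based} sparsifiers of quality $1+\eps$ can require $k^{\widetilde\Omega(1/\eps)}$ vertices. This is polynomial for fixed $\eps$. Their instances are quasi-bipartite, so they do have small sparsifiers of the unrestricted kind. Recently Chen, Tan and Yang~\cite{CTY} proved a polylogarithmic lower bound on the quality of contraction-based multicommodity flow sparsifiers with $k\cdot 2^{(\log k)^{\gamma}}$ vertices, for a constant $\gamma<1$.

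\paragraph{Bounds in terms of capacity.}
If the capacities are integers and the edges at the terminals have total capacity $C$, there are sparsifiers of size $O(C^3)$, with constant quality~\cite{Chuzhoy} and even with quality $1$~\cite{KW}. There are also exact sketches of size $O(kC^2)$; see~\cite{AKLT}. Our lower bound shows that the dependence on $C$ cannot be traded for a reasonable dependence on $k$ by giving up a small constant factor.

\subsection{Our Results}

\paragraph{The lower bound.}
Our main result is the following.

\begin{theorem}\label{thm:main}
There are absolute constants $c,\eps_0,K>0$ with the following property. For every $0<\eps\le\eps_0$ and every integer $k\ge K/\eps^2$, there is an undirected graph with integer capacities and $k$ terminals for which every sparsifier of quality $1+\eps$ has at least
\[
2^{(\eps^2k)^{c/\eps^2}}
\]
vertices.
\end{theorem}

The two ends of the range of $\eps$ give the following statements.

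\begin{corollary}\label{cor:main}
In the worst case over undirected graphs with $k$ terminals:
\begin{enumerate}[(i)]
\item For every $t>0$ there is a constant $\eps>0$ such that sparsifiers of quality $1+\eps$ need at least $2^{k^t}$ vertices for all large $k$.
\item Sparsifiers of quality $1+\sqrt{K/k}$ need $2^{2^{\Omega(k)}}$ vertices.
\end{enumerate}
\end{corollary}

By part (i), an approximate sparsifier can be superpolynomially larger than the complete table of exact cut values, even at constant accuracy. By part (ii), no upper bound of the form $2^{\poly(k/\eps)}$ holds. Part (ii) also matches the exact construction of~\cite{HKNR} up to the constant in the top exponent.

\paragraph{Flows.}
A multicommodity flow sparsifier is a cut sparsifier of the same quality (see~\cite{CT}), so the lower bounds apply to flow sparsifiers too. They also apply to approximate dynamic sketches for $s$-$t$ maximum flow that take the form of a graph (Corollary~\ref{cor:flow}).

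\paragraph{Techniques.}
There are only $2^k$ cut values, so counting cut functions does not lead to bounds of this size. We show instead that a sparsifier must contain an approximate copy of a structure hidden in $G$. The structure consists of a huge set $\Omega$, four permutations of $\Omega$, and a much smaller family $\cA$ of subsets of $\Omega$. The proof has three steps.

First, we build a gadget that lets the terminals select a member $A\in\cA$ and sets an output vertex to $\one[\omega\in A]$. One terminal for each member of $\cA$ would make the cut values about $|\cA|$ times larger than the effect we want to observe. Our gadget keeps this ratio constant when $|\cA|$ is any fixed power of $k$. This is what allows $\eps$ to be a constant.

Second, we join two collections of these gadgets by wires indexed by $\Omega$. A switch chooses the permutation according to which the wires are connected. By uncrossing cuts and comparing two maximum flows, we extract from any sparsifier approximate versions of the sets in $\cA$ and of the permutations.

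Third, we choose the structure so that it has no small approximation. The permutations generate an expander. The sets in $\cA$ encode the points of $\Omega$ together with proofs of proximity. This encoding allows us to correct the errors of the sparsifier before applying expansion.

Several ideas are borrowed. Chambolle, Goldman and Novaga~\cite[Section~7]{CGN} use cheap hyperplanes to produce prescribed anisotropic perimeters, and our gadget is a high-dimensional variant of that construction. Euclidean geometry enters lower bounds for sparsifiers in~\cite{MM}. Our sampling of terminals is the second-moment form of soft covering~\cite{Wyner}. The bundle of permuted wires was suggested by Potechin's amortized branching programs~\cite{Potechin}. Forcing a large object through constant-accuracy local tests is familiar from the self-testing of quantum states~\cite{NV}.

\paragraph{Organization.}
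Section~\ref{sec:lookup} constructs the lookup gadget. Section~\ref{sec:rigidity} defines the hard graph and extracts the approximate structure from its sparsifiers. Section~\ref{sec:system} gives a structure with no small approximation. Section~\ref{sec:lower} combines these results, and Section~\ref{sec:conclusion} lists what remains open.

\paragraph{Notation.}
We identify a vertex set with its indicator, and say that a vertex has value $1$ or $0$ in a cut. We write $\varphi$ and $\Phi$ for the standard normal density and distribution function, and $\gamma$ for the standard Gaussian density on $\R^d$. For a weight function $\mu$ and a set $a$, we put $\mu(a)=\sum_{x\in a}\mu(x)$. Distances between words are relative Hamming distances. We use two standard properties of cut functions:
\[
\cut(U\cap U')+\cut(U\cup U')\le \cut(U)+\cut(U'),\qquad
\cut(U\setminus U')+\cut(U'\setminus U)\le \cut(U)+\cut(U').
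\]
They are called submodularity and posimodularity.

\section{A Lookup Gadget}\label{sec:lookup}

This section constructs a graph that reads an entry of an arbitrary table. The index of the entry is encoded on the terminals, and the value is the preferred side of an output vertex. Put $K_1=10^{12}$ and $c_1=10^{-8}/32$.

\begin{theorem}\label{thm:lookup}
Let $0<\rho\le 1/2$, and let $\kappa,m$ be positive integers with
\begin{equation}\label{eq:hyp}
\rho^2\kappa\ge K_1\qquad\text{and}\qquad 2m\le(\rho^2\kappa)^{c_1/\rho^2}.
\end{equation}
There are a set $R$ of $\kappa$ terminals and subsets $S_1,\dots,S_m\subseteq R$ with the following property. Put $S_\bot=\emptyset$ and $S_\top=R$. For every table $g:\{1,\dots,m,\bot,\top\}\to\{0,1\}$ with $g(\bot)=0$ and $g(\top)=1$, there is a graph $L_g$ with terminal set $R\cup\{o\}$ such that, for every index $y$,
\[
L_g(y,g(y))\le 20/\rho
\qquad\text{and}\qquad
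L_g(y,1-g(y))\ge L_g(y,g(y))+1 .
\]
Here $L_g(y,0)=\mc_{L_g}(S_y)$ and $L_g(y,1)=\mc_{L_g}(S_y\cup\{o\})$.
\end{theorem}

The sets $S_y$ do not depend on the table. Note also that $L_g(\bot,0)=L_g(\top,1)=0$.

\subsection{The Construction}

Let $d=\lfloor \ln(\rho^2\kappa)/(4\rho^2)\rfloor$ and $\zeta=10^{-4}$. For $v\in\R^d$, let $p_v$ be the density of the Gaussian with mean $\rho v$ and covariance $(1-\rho^2)I$. Define the odd increasing function
\[
\beta(u)=2\Phi\!\left(\rho u/\sqrt{1-\rho^2}\right)-1 .
\]

\begin{lemma}\label{lem:sample}
There are unit vectors $\theta_1,\dots,\theta_m\in\R^d$ and points $v_1,\dots,v_\kappa\in\R^d$ such that $|\ip{\theta_y}{\theta_{y'}}|\le\zeta$ for $y\ne y'$, and such that the functions
\[
\sigma(z)=\frac1\kappa\sum_i p_{v_i}(z),\qquad
\sigma_y(z)=\frac1\kappa\sum_i \operatorname{sgn}\ip{\theta_y}{v_i}\;p_{v_i}(z)
\]
satisfy
\[
\int|\sigma-\gamma|\le 0.004\rho,\qquad
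\int\bigl|\sigma_y(z)-\beta(\ip{\theta_y}{z})\gamma(z)\bigr|\,dz\le0.004\rho\quad\text{for all }y.
\]
Here $\operatorname{sgn}0=-1$.
\end{lemma}

\begin{proof}
We have $d\ge\ln(\rho^2\kappa)/(8\rho^2)$, so \eqref{eq:hyp} gives $2m\le e^{\zeta^2d/4}$. Choose $2m$ independent uniform vectors in $\{\pm d^{-1/2}\}^d$. By Hoeffding's inequality, a given pair has inner product larger than $\zeta$ in absolute value with probability at most $2e^{-\zeta^2d/2}$. By the union bound, we may fix $2m$ vectors for which this happens for no pair.

Now draw $v_1,\dots,v_\kappa$ independently from $\gamma$. The identity $\gamma(v)p_v(z)=\gamma(z)p_z(v)$ gives $\E\sigma=\gamma$ and $\E\sigma_y(z)=\beta(\ip{\theta_y}{z})\gamma(z)$. A Gaussian integration in each coordinate gives
\[
\E_v\int p_v^2/\gamma=(1-\rho^2)^{-d}\le e^{2\rho^2d}\le\sqrt{\rho^2\kappa}.
\]
Let $f$ be $\sigma$ or one of the functions $\sigma_y$. It is an average of $\kappa$ independent terms, so Cauchy--Schwarz yields
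\[
\E\int|f-\E f|\le\left(\int\frac{\operatorname{Var} f}{\gamma}\right)^{1/2}
\le\left(\frac{\sqrt{\rho^2\kappa}}{\kappa}\right)^{1/2}
=\frac{\rho}{(\rho^2\kappa)^{1/4}}\le0.001\rho .
\]
Fix the points so that the error of $\sigma$, plus the average error of the $2m$ functions $\sigma_y$, is at most $0.002\rho$. At least $m$ of these functions have error at most $0.004\rho$, and we keep the corresponding vectors.
\end{proof}

Let $R=\{1,\dots,\kappa\}$ and $S_y=\{i:\ip{\theta_y}{v_i}>0\}$. For a subset $F$ of a hyperplane, let $\area(F)$ be the integral of $\gamma$ over $F$ with respect to $(d-1)$-dimensional volume.

\begin{construction}{The graph $L_g$.}
\begin{enumerate}
\item For $y=1,\dots,m$, take the hyperplane $\{z:\ip{\theta_y}{z}=1-2g(y)\}$. Create one non-terminal vertex for each open cell of the resulting arrangement.
\item Join two cells that share a facet $F$ by an edge of capacity $\frac{\rho}{100}\area(F)$.
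\item Join each cell $W$ to each terminal $i\in R$ with capacity $\frac1\kappa\int_W p_{v_i}$.
\item Join each cell $W$ to the output $o$ with capacity $\frac{\rho}{10}\int_W\gamma$.
\item Multiply all capacities by $20/\rho$.
\end{enumerate}
\end{construction}

On input $S_y$, the terminals favor a cut that is perpendicular to $\theta_y$. Only one hyperplane has this direction, and imitating it with pieces of the others is expensive. The position of this hyperplane determines whether most of the Gaussian measure gets value $1$ or value $0$, and the output follows the majority.

\subsection{Correctness}

\begin{proof}[Proof of Theorem~\ref{thm:lookup}]
We work with the capacities before the last step. We must show that the correct output costs at most $1$, and that the wrong output costs at least $\rho/20$ more than the correct one. The first claim follows by giving all cells the value $g(y)$, since the edges at $R$ have total capacity $1$.

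An assignment of values to the cells is a function $\chi:\R^d\to\{0,1\}$, defined almost everywhere. Let $\Per(\chi)$ be the total area of the facets across which it changes. On input $\bot$ with output $1$, the cost is at least
\[
\int\chi\sigma+\frac\rho{10}\int(1-\chi)\gamma\ \ge\ \frac\rho{10}-0.004\rho\ \ge\ \frac\rho{20}.
\]
The correct output costs $0$. The input $\top$ is the same after complementing all values.

Now fix $y\in\{1,\dots,m\}$, and write $u=\ip{\theta_y}{z}$. With output $b$, the cost of $\chi$ is
\[
\frac{|S_y|}{\kappa}-\int\chi\sigma_y+\frac\rho{10}\int|\chi-b|\gamma+\frac\rho{100}\Per(\chi).
\]
By Lemma~\ref{lem:sample}, this is within $0.004\rho$ of $|S_y|/\kappa+J_b(\chi)$, where
\[
J_b(\chi)=-\int\chi\,\beta(u)\gamma+\frac\rho{10}\int|\chi-b|\gamma+\frac\rho{100}\Per(\chi).
\]
The value of $J$ does not change if we reflect the arrangement through the origin, replace $\chi(z)$ by $1-\chi(-z)$, and replace $b$ by $1-b$. We may therefore assume that $g(y)=1$, so that the hyperplane of $y$ is $\{u=-1\}$.

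Put $I=\int_{-1}^\infty\beta\varphi=\int_1^\infty\beta\varphi$. Since $\rho\le1/2$, we have $\beta(u)\le\rho u$ for $u\ge0$, and $\beta(1)\ge2\rho\,\varphi(1/2)\ge0.7\rho$. Hence
\begin{equation}\label{eq:numbers}
I\ge0.11\rho,\qquad \int_0^\infty\beta\varphi\le0.4\rho,\qquad \int_3^\infty\beta\varphi\le0.005\rho .
\end{equation}
For the correct output, the assignment $\chi^*=\one[u>-1]$ gives
\begin{equation}\label{eq:right}
J_1(\chi^*)=-I+\frac\rho{10}\Phi(-1)+\frac\rho{100}\varphi(1)\le -I+0.02\rho .
\end{equation}
We claim that every assignment satisfies
\begin{equation}\label{eq:wrong}
J_0(\chi)\ge -I+0.08\rho .
\end{equation}
Given the claim, the difference between the two minimum cuts is at least $0.06\rho-0.008\rho\ge\rho/20$, as required.

To prove the claim, restrict $\chi$ to the line $\{z'+u\theta_y:u\in\R\}$, where $z'$ is a standard Gaussian vector in $\theta_y^\perp$. Almost surely the restriction is piecewise constant and jumps only in relative interiors of facets. Let $F$ be a facet in the hyperplane of some $y'\neq y$. Projection onto $\theta_y^\perp$ multiplies volumes in that hyperplane by $|\ip{\theta_y}{\theta_{y'}}|\le\zeta$. Thus the expectation of $\varphi(u)$ at the point where the line meets $F$, counted as zero if it misses $F$, is at most $\zeta\area(F)$. It follows that $J_0(\chi)$ is at least the expectation of
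\[
j=-\int_{\R}\chi\beta\varphi+\frac\rho{10}\int_{\R}\chi\varphi+100\rho\sum_{\text{jumps }u\ne-1}\varphi(u).
\]
We show that $j\ge-I+0.08\rho$ on each such line, using \eqref{eq:numbers}.
\begin{itemize}
\item Suppose that there is a jump in $[-3,3]\setminus\{-1\}$. Since $\varphi(3)>0.0044$, we get $j\ge-0.4\rho+0.44\rho>0$.
\item Suppose that $\chi=0$ on $(-3,-1)$ and $\chi=1$ on $(-1,3)$. Then $\int\chi\beta\varphi\le I$ and $\int\chi\varphi\ge\Phi(3)-\Phi(-1)\ge0.8$. Hence $j\ge-I+0.08\rho$.
\item In the remaining cases, $\chi$ takes the values $(0,0)$, $(1,1)$ or $(1,0)$ on these two intervals. Then $\int_{-3}^3\chi\beta\varphi\le0$, and so $j\ge-0.005\rho$.
\end{itemize}
Since $I\ge0.11\rho$, the required bound holds in all three cases. This proves \eqref{eq:wrong}.
\end{proof}

\section{From Sparsifiers to Models}\label{sec:rigidity}

We now describe the structure hidden in the hard graph, and the sense in which a sparsifier must reproduce it.

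\begin{definition}\label{def:model}
A \emph{system} $\cS$ consists of a nonempty finite set $\Omega$, permutations $\pi_0,\dots,\pi_4$ of $\Omega$ with $\pi_0$ the identity, and a family $\cA$ of subsets of $\Omega$ that contains $\emptyset$ and $\Omega$. We write $\vol(A)=|A|/|\Omega|$.

A \emph{$\Delta$-model} of $\cS$ consists of finite sets $X,Z$ with nonnegative weights $\mu,\nu$, subsets $a_A\subseteq X$ and $b_A\subseteq Z$ for each $A\in\cA$, and nonnegative weights $\Gamma_0,\dots,\Gamma_4$ on $X\times Z$, such that:
\begin{enumerate}[(M1)]
\item $\mu(X),\nu(Z)\le1+\Delta$, and $\mu(a_A)\ge\vol(A)-\Delta$ for all $A\in\cA$.
\item $\mu(a_A\cap a_B)\le\Delta$ whenever $A,B\in\cA$ are disjoint.
\item Each $\Gamma_i$ has total weight at least $1-\Delta$, and its marginals are pointwise at most $\mu$ and $\nu$.
\item If $A$ and $B=\pi_i(A)$ both belong to $\cA$, then
$\Gamma_i\{(x,z):\one[x\in a_A]\ne\one[z\in b_B]\}\le\Delta$.
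\end{enumerate}
The \emph{size} of the model is $|X|$.
\end{definition}

The same $\Gamma_i$ has to work for all $A$ in (M4). It plays the role of the permutation $\pi_i$.

\begin{theorem}\label{thm:rigidity}
Let $\cS$ be a system, and suppose that $0<\rho\le1/2$, $\kappa$ and $m=|\cA|$ satisfy \eqref{eq:hyp}. There is a graph $G$ with $2\kappa+12$ terminals such that, for every $\xi>0$ and every sparsifier $H$ of $G$ of quality $1+\xi$, the system $\cS$ has a $(920\,\xi/\rho)$-model of size at most $|V(H)|$.
\end{theorem}

\subsection{The Hard Graph}

Apply Theorem~\ref{thm:lookup}. Use the members of $\cA$ as table indices, with $\emptyset$ as $\bot$ and $\Omega$ as $\top$. This gives a set $S_A\subseteq R$ for each $A\in\cA$. For $\omega\in\Omega$, let $g_\omega$ be the table with $g_\omega(A)=\one[\omega\in A]$, and with value $0$ at unused indices.

\begin{construction}{The graph $G$.}
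\begin{enumerate}
\item The terminals are two copies $R,R'$ of the set $R$, and twelve \emph{controls} $t_0,t_1,u_0,\bar u_0,\dots,u_4,\bar u_4$.
\item For each $\omega\in\Omega$, attach a copy of $L_{g_\omega}$ to $R$, with a new non-terminal output $o_\omega$. Attach another copy to $R'$, with a new non-terminal output $o'_\omega$.
\item For each $\omega$, add vertices $\ell_\omega,r_\omega$ and unit edges $(o_\omega,\ell_\omega)$ and $(o'_\omega,r_\omega)$.
\item For each $\omega$ and each $i\in\{0,\dots,4\}$, add a \emph{switch} made of two new vertices. The first has unit edges to $\ell_\omega,\ r_{\pi_i\omega},\ t_0,\ u_i$. The second has unit edges to $\ell_\omega,\ r_{\pi_i\omega},\ t_1,\ \bar u_i$.
\item Divide all capacities by $|\Omega|$.
\end{enumerate}
\end{construction}

Let $T$ be the set of terminals, and let $S'_B$ be the copy of $S_B$ in $R'$. \emph{State $i$} of the controls is the set $C_i=\{t_1,u_i\}\cup\{\bar u_j:j\ne i\}$. Define
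\[
\alpha_A=\frac1{|\Omega|}\sum_{\omega\in\Omega}L_{g_\omega}\bigl(A,g_\omega(A)\bigr).
\]
Then $0\le\alpha_A\le20/\rho$ and $\alpha_\emptyset=\alpha_\Omega=0$.

\begin{lemma}\label{lem:values}
For all $A,B\in\cA$ and all $i$,
\begin{align}
\mc_G(S_A)&=\alpha_A+\vol(A),\label{eq:v1}\\
\mc_G\bigl(S_A\cup(T\setminus R)\bigr)&=\alpha_A+1-\vol(A),\label{eq:v2}\\
\mc_G(S_A\cup S'_B\cup C_i)&=\alpha_A+\alpha_B+10+\vol\bigl(A\sd\pi_i^{-1}(B)\bigr).\label{eq:v3}
\end{align}
The first two identities also hold with $R'$ and $S'_A$ in place of $R$ and $S_A$.
\end{lemma}

\begin{proof}
We count costs before dividing by $|\Omega|$. Suppose that an output vertex has the wrong value for its table. Correcting it and re-optimizing its gadget saves at least $1$ inside the gadget, and costs at most $1$ on its only other edge. So we may assume that all outputs are correct and all gadgets are cut optimally.

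For \eqref{eq:v1}, give value $0$ to every vertex outside the gadgets attached to $R$. Outside the gadgets, this cuts one edge for each $\omega\in A$. It is optimal because there are edge-disjoint paths from the vertices $o_\omega$, $\omega\in A$, through $\ell_\omega$ and a switch vertex to $t_0$. The proof of \eqref{eq:v2} is the same with the values $0$ and $1$ exchanged, and the statements for $R'$ are symmetric.

For \eqref{eq:v3}, consider a switch whose two ends have values $\ell,r\in\{0,1\}$. If its index is $i$, each of its vertices is adjacent to one control of each value, so its optimal cost is $2+2|\ell-r|$. Otherwise its first vertex is adjacent to two controls of value $0$, and its second to two controls of value $1$. Its optimal cost is then $(\ell+r)+(2-\ell-r)=2$. Thus, outside the gadgets, $\omega$ contributes
\[
10+|o_\omega-\ell_\omega|+2|\ell_\omega-r_{\pi_i\omega}|+|r_{\pi_i\omega}-o'_{\pi_i\omega}|.
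\]
These terms can be minimized separately, and the minimum is $10+\bigl|\one[\omega\in A]-\one[\pi_i\omega\in B]\bigr|$.
\end{proof}

For the rest of the section, fix a sparsifier $H$ of quality $1+\xi$, and put $\delta=46\xi/\rho$. All values in Lemma~\ref{lem:values} are at most $40/\rho+11\le46/\rho$. So in $H$ each of them is at least its value in $G$, and exceeds it by at most $\delta$. We will construct a $20\delta$-model.

\subsection{Recovering the Sets}

Let $X$ and $Z$ be minimum cuts of $H$ subject to $X\cap T=R$ and $Z\cap T=R'$. By posimodularity, $X\setminus Z$ and $Z\setminus X$ are also such minimum cuts. We may therefore take $X$ and $Z$ to be disjoint. For $x\in X$, let $\mu(x)$ be the capacity of the edges from $x$ to $V(H)\setminus X$. Define $\nu$ on $Z$ in the same way. By \eqref{eq:v1},
\begin{equation}\label{eq:mass}
\mu(X)\le1+\delta,\qquad\nu(Z)\le1+\delta .
\end{equation}

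Let $h$ and $h'$ be the cut functions of the induced graphs $H[X]$ and $H[Z]$. Call $a\subseteq X$ an \emph{$A$-set} if $a\cap R=S_A$, and define its \emph{excess} as $e(a)=h(a)-\alpha_A+\delta/2$. Define $B$-sets $b\subseteq Z$ and their excess $e'(b)$ in the same way. The index $A$ or $B$ will always be clear from the context. Comparing the cuts $a$ and $a\cup(V(H)\setminus X)$ with \eqref{eq:v1} and \eqref{eq:v2}, we see that every $A$-set satisfies
\begin{equation}\label{eq:two}
h(a)+\mu(a)\ge\alpha_A+\vol(A),\qquad h(a)+\mu(X\setminus a)\ge\alpha_A+1-\vol(A).
\end{equation}

The next lemma says that $A$-sets of small excess nearly agree on the boundary of $X$.

\begin{lemma}\label{lem:unique}
Any two $A$-sets $a,a'\subseteq X$ satisfy $\mu(a\sd a')\le e(a)+e(a')$. In particular, excesses are nonnegative. The same holds in $Z$.
\end{lemma}

\begin{proof}
Apply the first inequality of \eqref{eq:two} to $a\cap a'$ and the second to $a\cup a'$. Adding them and using submodularity gives
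\[
h(a)+h(a')+\mu(X)-\mu(a\sd a')\ge2\alpha_A+1 .
\]
Now use \eqref{eq:mass}. Nonnegativity is the case $a=a'$.
\end{proof}

Let $a_A\subseteq X$ and $b_A\subseteq Z$ be $A$-sets of minimum excess. We may take $a_\emptyset=b_\emptyset=\emptyset$, $a_\Omega=X$ and $b_\Omega=Z$, since these sets cut no edge of $H[X]$ or $H[Z]$.

Let $H^\circ$ be obtained from $H$ by deleting the edges inside $X$ and the edges inside $Z$. For arbitrary $a\subseteq X$ and $b\subseteq Z$, define
\[
M_i(a,b)=\min\bigl\{\cut_{H^\circ}(U):\ U\cap X=a,\ U\cap Z=b,\ (U\cap T)\setminus(R\cup R')=C_i\bigr\}.
\]
Then $\mc_H(S_A\cup S'_B\cup C_i)$ is the minimum of $h(a)+h'(b)+M_i(a,b)$ over $A$-sets $a$ and $B$-sets $b$. In $H^\circ$, the vertices of $X$ and $Z$ have weighted degrees $\mu$ and $\nu$. Hence
\begin{equation}\label{eq:lip}
|M_i(a,b)-M_i(a',b')|\le\mu(a\sd a')+\nu(b\sd b').
\end{equation}
Applying \eqref{eq:v3} to $(A,B)=(\Omega,\emptyset)$ and $(\emptyset,\Omega)$ gives
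\begin{equation}\label{eq:eleven}
M_i(X,\emptyset)\ge11,\qquad M_i(\emptyset,Z)\ge11 .
\end{equation}

\begin{lemma}\label{lem:tight}
For every $A\in\cA$, the sets $a_A$ and $b_A$ have excess at most $3\delta$. If $A$ and $B=\pi_i(A)$ belong to $\cA$, then $M_i(a_A,b_B)\le10+5\delta$.
\end{lemma}

\begin{proof}
Compare an arbitrary pair $(a,b)$ with both $(X,\emptyset)$ and $(\emptyset,Z)$. By \eqref{eq:lip} and \eqref{eq:eleven}, $2M_i(a,b)\ge22-\mu(X)-\nu(Z)$. Thus $M_i(a,b)\ge10-\delta$.

Suppose now that $B=\pi_i(A)$, and let $(a,b)$ attain $\mc_H(S_A\cup S'_B\cup C_i)$. This value is at most $\alpha_A+\alpha_B+10+\delta$. In terms of excesses,
\[
e(a)+e'(b)+M_i(a,b)\le10+2\delta,
\]
and therefore $e(a)+e'(b)\le3\delta$. Taking $i=0$ and $B=A$ proves the first statement. For general $i$, Lemma~\ref{lem:unique} gives $\mu(a\sd a_A)\le2e(a)$ and $\nu(b\sd b_B)\le2e'(b)$. By \eqref{eq:lip},
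\[
M_i(a_A,b_B)\le M_i(a,b)+2e(a)+2e'(b)\le10+5\delta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sets}
We have $|\mu(a_A)-\vol(A)|\le4\delta$ for all $A\in\cA$. If $A,B\in\cA$ are disjoint, then $\mu(a_A\cap a_B)\le9\delta$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:tight} gives $h(a_A)\le\alpha_A+2.5\delta$, and likewise for $h'(b_A)$. The first statement follows from \eqref{eq:two} and \eqref{eq:mass}.

For disjoint $A$ and $B$, apply \eqref{eq:v3} with $i=0$, and then \eqref{eq:lip} and Lemma~\ref{lem:tight}:
\begin{align*}
\alpha_A+\alpha_B+10+\vol(A)+\vol(B)
&\le h(a_A)+h'(b_B)+M_0(a_A,b_B)\\
&\le\alpha_A+\alpha_B+5\delta+M_0(a_B,b_B)+\mu(a_A\sd a_B)\\
&\le\alpha_A+\alpha_B+10+10\delta+\mu(a_A\sd a_B).
\end{align*}
Consequently $2\mu(a_A\cap a_B)=\mu(a_A)+\mu(a_B)-\mu(a_A\sd a_B)\le18\delta$.
\end{proof}

\subsection{Recovering the Permutations}

In each state of the controls, we compare a maximum flow that uses $X$ as a source with one that uses $Z$ as a source. Taking their difference cancels the flow between the controls and leaves a flow from $X$ to $Z$.

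\begin{lemma}\label{lem:coupling}
For each $i$ there is a nonnegative weight function $\Gamma_i$ on $X\times Z$, of total weight at least $1-14\delta$ and with marginals at most $\mu$ and $\nu$, such that for all $a\subseteq X$ and $b\subseteq Z$,
\[
\Gamma_i\{(x,z):\one[x\in a]\ne\one[z\in b]\}\le M_i(a,b)-10+13\delta .
\]
\end{lemma}

\begin{proof}
In $H^\circ$, merge the controls in $C_i$ into a vertex $s$, and merge the other controls into a vertex $t$. By a \emph{flow} we mean an antisymmetric function on the edges that respects the capacities and is conserved outside $X\cup Z\cup\{s,t\}$. Write $F[W]$ for the net outflow of $F$ from a vertex or vertex set $W$.

Every flow satisfies $|F[x]|\le\mu(x)$ on $X$ and $|F[z]|\le\nu(z)$ on $Z$. By weak duality and Lemma~\ref{lem:tight}, applied to $A=\emptyset$ and to $A=\Omega$, it also satisfies
\[
F[s]\le M_i(\emptyset,\emptyset)\le10+5\delta,\qquad -F[t]\le M_i(X,Z)\le10+5\delta .
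\]
By the max-flow min-cut theorem and \eqref{eq:eleven}, there are flows $F^+$ and $F^-$ with
\[
F^+[s]+F^+[X]=-F^+[t]-F^+[Z]\ge11,\qquad
F^-[s]+F^-[Z]=-F^-[t]-F^-[X]\ge11 .
\]
Combining these bounds with \eqref{eq:mass}, we obtain
\[
F^+[X],\ -F^+[Z],\ F^-[Z],\ -F^-[X]\ \ge\ 1-5\delta,
\qquad
F^\pm[s],\ -F^\pm[t]\ \in\ [10-\delta,\,10+5\delta].
\]

Put $F^0=(F^++F^-)/2$ and $D=(F^+-F^-)/2$. Then
\[
D[X]\ge1-5\delta,\qquad -D[Z]\ge1-5\delta,\qquad |D[s]|,\,|D[t]|\le3\delta,\qquad F^0[s]\ge10-\delta .
\]
On every edge, $|F^0|+|D|=\max(|F^+|,|F^-|)$ is at most the capacity. In particular, $|F^0[x]|+|D[x]|\le\mu(x)$ for $x\in X$, and likewise on $Z$. Summing gives
\[
\sum_{x\in X}|F^0[x]|\le6\delta,\qquad\sum_{z\in Z}|F^0[z]|\le6\delta .
\]
Let $U$ be a cut that attains $M_i(a,b)$, and let $\partial U$ be its set of edges. Then
\begin{equation}\label{eq:dcut}
M_i(a,b)\ge F^0[\{s\}\cup a\cup b]+\sum_{f\in\partial U}|D(f)|\ge10-13\delta+\sum_{f\in\partial U}|D(f)| .
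\end{equation}

Decompose $D$ into cycles and paths that follow its direction on each edge, with every path leading from a vertex of positive net outflow to a vertex of negative net outflow. Let $\Gamma_i(x,z)$ be the weight of the paths from $x\in X$ to $z\in Z$. The marginals of $\Gamma_i$ are at most $\mu$ and $\nu$.

The paths that start in $X$ have weight at least $1-5\delta$. The paths that end in $X$ have weight
\[
\frac12\Bigl(\sum_{x\in X}|D[x]|-D[X]\Bigr)\le3\delta,
\]
and those that end at $s$ or $t$ have weight at most $6\delta$. So $\Gamma_i$ has total weight at least $1-14\delta$. Finally, a path from $x$ to $z$ with $\one[x\in a]\ne\one[z\in b]$ uses an edge of $\partial U$. Inequality \eqref{eq:dcut} bounds the total weight of such paths as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Take $\Delta=20\delta=920\,\xi/\rho$. Conditions (M1) and (M2) follow from \eqref{eq:mass} and Lemma~\ref{lem:sets}. Condition (M3) is part of Lemma~\ref{lem:coupling}. For (M4), Lemmas~\ref{lem:coupling} and~\ref{lem:tight} give the bound $18\delta$. Since $X\subseteq V(H)$, the model has size at most $|V(H)|$.
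\end{proof}

\section{A System with No Small Model}\label{sec:system}

The last ingredient is a system in which polynomially many sets force every model to be exponentially large.

\begin{theorem}\label{thm:system}
There are absolute constants $0<\Delta_0\le1$ and $c_2\ge1$ such that, for every integer $n\ge2$, there is a system with $|\Omega|=4^n$ and $|\cA|\le n^{c_2}$ whose $\Delta_0$-models all have size greater than $|\Omega|/2$.
\end{theorem}

We use two published results. The first is the existence of assignment testers, also known as PCPs of proximity~\cite{BGHSV,DR}. We state the version of Dinur, with each symbol of its constant-size alphabet written as a constant number of bits.

\begin{lemma}[\cite{Dinur}]\label{lem:pcpp}
There are absolute constants $q$ and $\tau>0$ with the following property. Let a Boolean circuit of size $s$, counting its inputs, accept a nonempty set $\cW$ of words. Then there is a list of $\poly(s)$ constraints, each involving at most $q$ Boolean variables, over the input variables and $\poly(s)$ auxiliary variables, such that:
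\begin{enumerate}[(i)]
\item every word of $\cW$ extends to an assignment that satisfies all constraints;
\item an assignment whose input part is at distance $\lambda$ from $\cW$ violates at least a $\tau\lambda$ fraction of the constraints.
\end{enumerate}
\end{lemma}

The second is the expander of Margulis, in the form analyzed by Gabber and Galil.

\begin{lemma}[\cite{GG}; see {\cite[Section~8]{HLW}}]\label{lem:expander}
For a positive integer $N$, consider the following permutations of $\mathbb Z_N^2$:
\begin{align*}
\pi_1(x,y)&=(x+2y,\,y),&\pi_2(x,y)&=(x,\,y+2x),\\
\pi_3(x,y)&=(x+2y+1,\,y),&\pi_4(x,y)&=(x,\,y+2x+1).
\end{align*}
The $8$-regular multigraph with edges $\{\omega,\pi_i\omega\}$ has second eigenvalue at most $5\sqrt2$.
\end{lemma}

Consequently, at least $\frac{8-5\sqrt2}{2}|S|\ge0.4|S|$ edges leave any set $S$ with $|S|\le N^2/2$. Apply this to the level sets of a nonnegative function $P$ supported on at most $N^2/2$ points. Integrating over the levels gives
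\begin{equation}\label{eq:expand}
\sum_{i=1}^4\|P-P\circ\pi_i\|_1\ge0.4\,\|P\|_1 .
\end{equation}

\paragraph{Construction.}
Let $\Omega=\mathbb Z_{2^n}^2$, with the permutations of Lemma~\ref{lem:expander}, and write its elements as words of $2n$ bits. By the Gilbert--Varshamov bound, there is a linear encoding $\Enc:\{0,1\}^{2n}\to\{0,1\}^{20n}$ with relative distance at least $1/4$. Let $\cW$ consist of the words
\[
\bigl(\Enc(\pi_0\omega),\Enc(\pi_1\omega),\dots,\Enc(\pi_4\omega)\bigr),\qquad\omega\in\Omega .
\]
A circuit of size $\poly(n)$ accepts $\cW$: it recovers a candidate $\omega$ from the first block by a linear map, recomputes all five blocks, and compares. Apply Lemma~\ref{lem:pcpp} to this circuit. For each $\omega$, fix a satisfying assignment $\Pi_\omega$ that extends its word. We write $(i,l)$ for the input variable in position $l$ of block $i$.

The family $\cA$ consists of $\emptyset$, $\Omega$ and the following sets:
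\begin{itemize}
\item $A_{v,0}=\{\omega:\Pi_\omega(v)=0\}$ and $A_{v,1}=\{\omega:\Pi_\omega(v)=1\}$, for each variable $v$;
\item $B_{j,\eta}=\{\omega:\Pi_\omega\text{ agrees with }\eta\}$, for each constraint $j$ and each satisfying assignment $\eta$ of its variables.
\end{itemize}
Then $|\cA|\le n^{c_2}$ for a suitable constant $c_2$. Moreover,
\begin{equation}\label{eq:shift}
\pi_i\bigl(A_{(i,l),1}\bigr)=A_{(0,l),1}\qquad\text{for all }i\text{ and }l.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Consider a $\Delta$-model of this system. All constants hidden in $O(\cdot)$ below depend only on $q$ and $\tau$.

\medskip\noindent\textbf{Step 1: decoding the points of $X$.}
Suppose that $A_1,\dots,A_r\in\cA$ are pairwise disjoint and cover $\Omega$. By (M1) and (M2), the union of the sets $a_{A_1},\dots,a_{A_r}$ has weight at least $1-r\Delta-\binom r2\Delta$. So these sets cover $X$ except for weight $O(r^2\Delta)$.

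For $x\in X$, define an assignment $f_x$ by $f_x(v)=\one[x\in a_{A_{v,1}}]$. Fix a constraint $j$. The sets $B_{j,\eta}$ partition $\Omega$, and so do $A_{v,0}$ and $A_{v,1}$ for each $v$. Also, $B_{j,\eta}$ is disjoint from $A_{v,1-\eta(v)}$ for each variable $v$ of $j$. Hence, outside a set of weight $O(\Delta)$, every $x\in X$ has the following properties:
\begin{itemize}
\item $x\in a_{B_{j,\eta}}$ for some satisfying assignment $\eta$;
\item for this $\eta$ and each variable $v$ of $j$, we have $x\notin a_{A_{v,1-\eta(v)}}$;
\item for each variable $v$ of $j$, we have $x\in a_{A_{v,0}}\cup a_{A_{v,1}}$.
\end{itemize}
For such an $x$, the assignment $f_x$ agrees with $\eta$ and satisfies $j$.

Call $x$ \emph{good} if $f_x$ violates less than a $\tau/200$ fraction of the constraints. Averaging over $j$ and using Markov's inequality, the points that are not good have weight $O(\Delta)$. If $x$ is good, Lemma~\ref{lem:pcpp} puts the input part of $f_x$ within distance $1/200$ of $\cW$. So there is $\omega(x)\in\Omega$ such that, for every $i$, block $i$ of $f_x$ is within distance $1/40$ of $\Enc(\pi_i\omega(x))$. For the other points, choose $\omega(x)$ arbitrarily.

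\medskip\noindent\textbf{Step 2: decoding the points of $Z$.}
For $z\in Z$, define a word $f'_z$ of length $20n$ by $f'_z(l)=\one[z\in b_{A_{(0,l),1}}]$. Choose $\omega'(z)\in\Omega$ so that $\Enc(\omega'(z))$ is a nearest codeword to $f'_z$.

Fix $i$. By \eqref{eq:shift} and (M4), for each $l$ the pairs $(x,z)$ with $f_x(i,l)\ne f'_z(l)$ have $\Gamma_i$-weight at most $\Delta$. Averaging over $l$, the pairs for which block $i$ of $f_x$ is at distance more than $1/40$ from $f'_z$ have weight at most $40\Delta$. For any other pair with $x$ good, $f'_z$ is within distance $1/20$ of $\Enc(\pi_i\omega(x))$. This is less than half the distance of the code, so $\omega'(z)=\pi_i\omega(x)$. By (M3),
\begin{equation}\label{eq:exact}
\Gamma_i\{(x,z):\omega'(z)=\pi_i\omega(x)\}\ge1-O(\Delta).
\end{equation}

\medskip\noindent\textbf{Step 3: expansion.}
Define $P(\omega)=\mu\{x:\omega(x)=\omega\}$ and $Q(\omega)=\nu\{z:\omega'(z)=\omega\}$. By \eqref{eq:exact} and the bounds on the marginals of $\Gamma_i$,
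\[
\sum_{\omega}\min\bigl(P(\omega),Q(\pi_i\omega)\bigr)\ge1-O(\Delta).
\]
Both $P$ and $Q$ have total weight at most $1+\Delta$, so $\|P-Q\circ\pi_i\|_1=O(\Delta)$. The case $i=0$ says that $\|P-Q\|_1=O(\Delta)$. Hence $\|P-P\circ\pi_i\|_1=O(\Delta)$ for every $i$.

On the other hand, $\|P\|_1=\mu(X)\ge1-\Delta$. If $\Delta$ is at most a small absolute constant $\Delta_0$, then \eqref{eq:expand} fails for $P$. Therefore $P$ is supported on more than $|\Omega|/2$ points, and $|X|>|\Omega|/2$.
\end{proof}

\section{The Size of Approximate Sparsifiers}\label{sec:lower}

\subsection{The Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
K=K_1,\qquad c'=c_1\Bigl(\frac{\Delta_0}{2760}\Bigr)^2,\qquad c=\frac{c'}{2c_2+1}.
\]
Choose $\eps_0>0$ so that $2760\,\eps_0/\Delta_0\le1/2$ and $K^{c/\eps_0^2}\ge2$. Given $\eps\le\eps_0$ and $k\ge K/\eps^2$, set
\[
\rho=\frac{2760\,\eps}{\Delta_0},\qquad
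\kappa=\Bigl\lfloor\frac{k-12}{2}\Bigr\rfloor,\qquad
Y=(\eps^2k)^{c/\eps^2},\qquad n=\lceil Y\rceil .
\]
Then $\rho\le1/2$ and $\kappa\ge k/3$, so $\rho^2\kappa\ge\eps^2k\ge K_1$. Also $Y\ge2$, so $2\le n\le Y^2$. The system of Theorem~\ref{thm:system} satisfies
\[
2|\cA|\le2n^{c_2}\le Y^{2c_2+1}=(\eps^2k)^{c'/\eps^2}\le(\rho^2\kappa)^{c_1/\rho^2}.
\]
Thus \eqref{eq:hyp} holds, and Theorem~\ref{thm:rigidity} gives a graph $G$ with $k-1$ or $k$ terminals.

Increase each capacity of $G$ by a factor of at most $1+\eps$ to make it rational. Add an isolated terminal if only $k-1$ are present, and call the result $\widehat G$. Let $H$ be a sparsifier of $\widehat G$ of quality $1+\eps$. Regarding the added terminal as a non-terminal, $H$ is a sparsifier of $G$ of quality $(1+\eps)^2\le1+3\eps$.

By Theorem~\ref{thm:rigidity}, the system has a model of size at most $|V(H)|$ with error $920\cdot3\eps/\rho=\Delta_0$. Theorem~\ref{thm:system} now gives
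\[
|V(H)|>4^n/2\ge2^n\ge2^Y .
\]
Scaling $\widehat G$ makes its capacities integers and does not change the size of its sparsifiers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (i), fix $\eps\le\eps_0$ with $c/\eps^2\ge t+1$. Then $(\eps^2k)^{c/\eps^2}\ge k^t$ for all large $k$. For (ii), take $\eps=\sqrt{K/k}$, which is at most $\eps_0$ for large $k$. Then $(\eps^2k)^{c/\eps^2}=K^{ck/K}=2^{\Omega(k)}$.
\end{proof}

\subsection{The $s$-$t$ Maximum Flow Problem}

In the dynamic sketching model~\cite{AKLT}, the potential edges between terminals have fixed capacities. A query $Q$ inserts a subset of them, producing a graph $G^Q$. Call an undirected graph $H$ on the same terminals a \emph{graph sketch} of quality $1+\eps$ if, for every $Q$, the maximum $s$-$t$ flow in $H^Q$ is between $1$ and $1+\eps$ times that in $G^Q$. The next statement follows from the correspondence between flows and cuts in~\cite{AKLT}; we check that it preserves the property of being a graph.

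\begin{corollary}\label{cor:flow}
For $\eps$ and $k$ as in Theorem~\ref{thm:main}, there is an instance of $s$-$t$ maximum flow with $k+2$ terminals for which every graph sketch of quality $1+\eps$ has at least $2^{(\eps^2k)^{c/\eps^2}}$ vertices.
\end{corollary}

\begin{proof}
Take $(G,T)$ from Theorem~\ref{thm:main} and add two isolated terminals $s,t$. Give every potential edge a capacity larger than twice the total capacity of $G$. For $S\subseteq T$, let $Q_S$ join $S$ to $s$ and $T\setminus S$ to $t$. The maximum flow in $G^{Q_S}$ is $\mc_G(S)$.

Let $H$ be a graph sketch, with edges of capacity zero removed. The answers to $Q_\emptyset$ and $Q_T$ are zero. So in $H$, neither $s$ nor $t$ is connected to any other terminal. Delete their components to obtain $H_0$. A minimum $s$-$t$ cut of $H^{Q_S}$ has value at most $(1+\eps)\mc_G(S)$, and therefore contains no inserted edge. Its value is thus $\mc_{H_0}(S)$. Hence $H_0$ is a sparsifier of $(G,T)$ of quality $1+\eps$.
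\end{proof}

\section{Conclusions}\label{sec:conclusion}

We showed that graphs which approximate all terminal cuts can require superexponential size at constant accuracy, and doubly exponential size at accuracy $\Theta(1/\sqrt k)$. The small approximate sparsifiers known for planar and quasi-bipartite graphs therefore have no counterpart in general.

Our constant $\eps_0$ is small. The proof relies on nearly tight cut inequalities and gives nothing for a large constant quality. We do not know whether exponential size is needed for every constant quality. We also do not know whether, for fixed $\eps$, an upper bound of the form $2^{k^{f(\eps)}}$ holds. Theorem~\ref{thm:main} shows that $f(\eps)$ would have to be $\Omega(1/\eps^2)$.

Finally, the lower bound concerns graphs and not general sketches, which never need more than $2^k$ numbers. It does not determine the number of bits needed to approximate all terminal cuts at constant accuracy. Nor does it settle the optimal size of exact sketches as a function of the terminal capacity $C$, a question posed in~\cite{AKLT}.

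\end{document}
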